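\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\bg}{\Upsilon}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\UU}{\mathfrak{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Global stability of two-dimensional Riemann solutions]{Global stability of two-dimensional Riemann solutions to the membrane equation and the Chaplygin gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L65, 35B35; 35L72, 35B40, 53A10}

\begin{abstract}
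In the light-cone gauge, the membrane equation describes potential flow of a Chaplygin gas. Its two-dimensional Riemann problem has self-similar solutions in which planar shocks cross and then merge into a subsonic region. We prove that these solutions are stable, and are global attractors, among all bounded potential flows satisfying the energy inequality. Neither the shocks nor the perturbation need be small, and the perturbation need not be regular. The main new ingredient is a monotonicity formula in the subsonic region. We also construct global smooth solutions in the basin of attraction: from all smoothed Riemann data of small amplitude, and from suitable smoothings of data of large amplitude. Small compactly supported perturbations of these smooth solutions decay in every $C^m$ norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The membrane equation and the Riemann problem}
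We study the equation
\begin{equation}\label{eq:membrane}
\partial_t\rho+\Div(\rho\nabla\Phi)=0,\qquad \rho=\bigl(2\partial_t\Phi+|\nabla\Phi|^2\bigr)^{-1/2},
\end{equation}
for a function $\Phi$ of $(t,x)\in[0,\infty)\times\R^2$. It says that the graph $z=\Phi(t,x)$ is a time-like minimal hypersurface for the Minkowski metric $|\D x|^2-2\,\D t\,\D z$. It is thus the \emph{membrane equation}, written for graphs in a null direction. With $v=\nabla\Phi$ and $c=1/\rho$, smooth solutions also solve the Euler equations of a \emph{Chaplygin gas} \cite{BH},
\begin{equation}\label{eq:euler}
\partial_t\rho+\Div(\rho v)=0,\qquad \partial_t(\rho v)+\Div(\rho v\otimes v)-\nabla c=0,
\end{equation}
whose sound speed is $c$. For weak solutions one adds the energy inequality
\begin{equation}\label{eq:energy}
\partial_tE+\Div\bigl((E-c)v\bigr)\le 0,\qquad E=\tfrac12\rho|v|^2+\tfrac12c .
\end{equation}

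The flat membrane is globally stable, by work of Brendle \cite{Brendle} and Lindblad \cite{Lindblad}; see \cite{GY} for recent progress on weakly decaying data. Abbrescia and Wong \cite{AW} asked whether the global plane-symmetric solutions allowed by the lack of genuine nonlinearity survive once the symmetry is broken. They proved this for a plane pulse on a membrane of dimension at least three. Liu and Zhou \cite{LZ} treated dimension two, and other equations were studied in \cite{AZ,CS}. In these works the background depends on one space variable. When plane fronts arrive from many directions, and connect different states, their interaction fills an expanding region with a wave that does not decay. On large scales one is then looking at a \emph{two-dimensional Riemann problem}, whose data are constant in sectors.

In one space dimension, Riemann solutions govern the large-time behavior of general solutions; see for instance \cite{CF}. The same is expected in two dimensions, and this is a main reason for studying them \cite{ZZ,Chen}. Much is now known about the \emph{existence} of self-similar solutions, which solve equations of mixed type. For polytropic potential flow we mention \cite{ChenFeldman,EL,CCHLW}, and \cite{CFX} for uniqueness and stability within a self-similar class. For the Chaplygin gas they were constructed by Serre \cite{Serre09,Serre11} and by Chen and Qu \cite{CQ}.

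Much less is known about their \emph{dynamical} stability. Planar rarefaction waves are unique among bounded admissible solutions \cite{CC,FK}. Planar shocks are not \cite{CDK,KM}, and the Chaplygin gas is no exception \cite{BKM}. We have found no result in the literature which shows that a large two-dimensional Riemann solution, with shocks and a subsonic region, attracts solutions that are not self-similar. We prove this here for \eqref{eq:membrane}.

\subsection{Main results and discussion}
By \emph{Riemann data} we mean data $(\rho,v)$ that are constant in the sectors between $N\ge2$ rays from the origin, with $\rho>0$ and with no jump in the tangential velocity. Each ray emits two planar shocks, and these cross one another. We call the data \emph{regular} if this process ends, without vacuum or concentration, in a finite pattern around a convex subsonic region $\Omega$; see Definition \ref{def:regular}. All data close to a constant are regular, and so are data whose solutions have arbitrarily large density ratios. We write $\bg$ for the potential of the self-similar solution and $(\rho_\bg,v_\bg)$ for its state.

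An \emph{admissible flow} is a Lipschitz function $\Phi$ on $[0,\infty)\times\R^2$ such that $\rho$, defined by \eqref{eq:membrane}, is bounded, and such that $(\rho,v)$ satisfies \eqref{eq:euler} and \eqref{eq:energy} weakly with initial data $(\rho_0,v_0)$, $v_0=\nabla\Phi(0,\cdot)$. Its \emph{bound} is the supremum of $\rho+1/\rho+|v|$, the data included. We use the representative for which $(\rho,\rho v)$ is weakly continuous in time.

\begin{thm}[Stability and global attraction]\label{thm:weak}
Fix regular Riemann data, of any size.
\begin{enumerate}
\item[(a)] Let $\Phi^n$ be admissible flows with a common bound, whose data converge in $L^1_{\rm loc}$ to the Riemann data. Then $(\rho^n,v^n)(t)\to(\rho_\bg,v_\bg)(t)$ in $L^1_{\rm loc}(\R^2)$, uniformly on bounded time intervals.
\item[(b)] Let $\Phi$ be any admissible flow whose data satisfy
\[
\lim_{R\to\infty}R^{-2}\int_{|x|<R}\bigl|(\rho_0,v_0)-(\rho_\bg,v_\bg)(0,\cdot)\bigr|\,\D x=0 .
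\]
Then $(\rho,v)(t,t\,\cdot)\to(\rho_\bg,v_\bg)(1,\cdot)$ in $L^1_{\rm loc}(\R^2)$ as $t\to\infty$.
\end{enumerate}
\end{thm}

Our second theorem produces global solutions to which (b) applies. Fix the rays, and take $R$ so large that their unit neighborhoods are disjoint in $\{|x|>R\}$. \emph{Smoothed Riemann data} are smooth data $(\rho_0,\nabla\Phi_0)$ with $\rho_0>0$ which, in $\{|x|>R\}$, are locally constant outside these half-strips and depend only on the normal variable inside each of them. Their values in the sectors form Riemann data. We call a solution \emph{globally smooth} if it exists for $t\ge0$ and if $\rho$, $1/\rho$, $v$ and all their derivatives are bounded.

\begin{thm}[Global smooth solutions]\label{thm:smooth}\leavevmode
\begin{enumerate}
\item[(a)] Fix the rays, the radius $R$ and a constant state. There are $m$ and $\epsilon>0$ such that all smoothed Riemann data within $\epsilon$ of that state in $C^m(\R^2)$ have globally smooth solutions.
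\item[(b)] Fix regular Riemann data of any size. Assume that no two density-decreasing shocks end at the same point of $\partial\Omega$. Then some smoothing of these data has a globally smooth solution.
\item[(c)] Each solution obtained in (a) or (b) is asymptotically stable: there is $\delta>0$ with the following property. For every compact set, all perturbations of $(\rho_0,\Phi_0)$ that are supported in it and small enough in $C^\infty$ have globally smooth solutions $(\tilde\rho,\tilde v)$, and for every $m$
\[
\|(\tilde\rho,\tilde v)(t)-(\rho,v)(t)\|_{C^m(\R^2)}\lesssim_m(1+t)^{-\delta}.
\]
\end{enumerate}
For all these solutions, $(\rho,v)(t,t\,\cdot)-(\rho_\bg,v_\bg)(1,\cdot)=O(t^{-1/2})$ in $C^\infty_{\rm loc}(\Omega)$.
\end{thm}

\begin{rmk}[Potential flow]
Theorem \ref{thm:weak} is false for general weak solutions of \eqref{eq:euler}--\eqref{eq:energy}. Indeed, \cite[Theorem 1.2]{BKM} gives infinitely many bounded solutions for certain planar data, which are regular in our sense.
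\end{rmk}

\begin{rmk}[Scope]
Theorem \ref{thm:weak} assumes that the flow exists and stays bounded. This cannot hold for all large data, since density can concentrate in finite time even in one dimension. We also do not treat vortex sheets, or Riemann data that are not regular.
\end{rmk}

\begin{rmk}[Width of the fronts]
A shock running into a constant state is a characteristic surface of that state, so any localized corrugation of it focuses in finite time. This is why Theorem \ref{thm:smooth} is stated for fronts of positive width. By scaling, the width can be as small as we like.
\end{rmk}

The usual route to a statement like Theorem \ref{thm:weak} is the relative energy method \cite{Dafermos,DiPerna}. It needs $\nabla v_\bg\in L^1_tL^\infty_x$, or at least a one-sided bound of this type. Here $v_\bg$ jumps across the shocks, and in the subsonic region its gradient has size $1/t$.

For the shocks we use the geometry of the membrane. We choose cutoffs that are functions on the ambient Minkowski space, evaluated on the graph of the \emph{unknown} solution. They move with that solution, and the relative energy flux through them has a sign. The flux entering through an unperturbed shock vanishes.

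In the subsonic region we do not compare with $\bg$ at all. Put $s=\log t$, $\xi=x/t$ and $q=\Phi/t-|\xi|^2/2$. We prove
\begin{equation}\label{eq:intro-mono}
\Bigl(\frac{\D^2}{\D s^2}+\frac{\D}{\D s}\Bigr)\int_\Omega\frac{\rho}{\sqrt q}\,\D\xi\ \ge\ \frac34\int_\Omega\frac{\rho\,(\partial_sq)^2}{q^{5/2}}\,\D\xi .
\end{equation}
This is a Lorentzian counterpart of the monotonicity formula for minimal surfaces. The energy that would replace the area ratio is infinite, but conservation of mass identifies its divergent part as a constant. What remains is bounded, and its limits at $s=\pm\infty$ turn out to be equal.

For Theorem \ref{thm:smooth}, we use that the subsonic part of $\bg$ is a cone over a minimal surface $\Sigma$ in hyperbolic space. In logarithmic time, perturbations solve a damped wave equation on $\Sigma$. The density is a positive Jacobi field, and it provides a spectral gap at every amplitude. This yields a global membrane. To see that the membrane is a graph, we compute the diffraction pattern at the end of each front.

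Several ideas are borrowed. The normal gauge and the hyperboloids are as in \cite{AW}. The reduction of large-time behavior to a scaling limit is that of Chen and Frid \cite{CF}, and comparing the two limits of a monotone quantity is familiar from \cite{GK}. The use of curl constraints as further conservation laws is in the spirit of \cite{Brenier,Duan}, and our damped energy is like that of \cite{AM}.

\subsection{Outline of the paper}
Section \ref{sec:bg} describes the background and Section \ref{sec:tools} collects the tools. Theorem \ref{thm:weak} is proved in Sections \ref{sec:super} and \ref{sec:mono}. Theorem \ref{thm:smooth} is proved, independently, in Sections \ref{sec:pert}--\ref{sec:close}. The appendices contain some algebra and a list of symbols.

\section{The background solution}\label{sec:bg}

The self-similar solutions below are those of \cite{Serre09,CQ}. We recall them in geometric form, and then prove the estimates we need near the sonic curve.

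\subsection{States and null vectors}
Write $X=(t,x,z)$, $\ip XX=|x|^2-2tz$ and $\Pi X=(t,x)$. The vectors
\[
e=(0,0,1),\qquad k(\eta)=(1,\eta,\tfrac12|\eta|^2),\quad \eta\in\R^2,
\]
are null and future-directed. We identify a state $(\rho,v)$ with the unit normal
\[
\nu=\rho\,\bigl(1,\ v,\ \tfrac12(|v|^2-c^2)\bigr)
\]
of the graph of $\Phi$. Since $\rho=-\ip\nu e$, a time-like surface is locally a graph exactly where $\rho\neq0$. For $t>0$ let $\xi=x/t$ and $u=z-|x|^2/(2t)$. Then
\begin{equation}\label{eq:null}
\ip\nu{k(\eta)}=\tfrac12\rho\,(c^2-|\eta-v|^2),\qquad U_\eta:=-\ip{k(\eta)}X=u+\tfrac12t|\xi-\eta|^2 .
\end{equation}
The circle $|\eta-v|=c$ is the \emph{sonic circle} of the state. The functions $U_\eta$ are nondecreasing along future causal curves. So is $u$, because its gradient is $-k(\xi)$.

\subsection{Plane fronts and their crossings}
Let $\mathcal P$ be an affine hyperplane with state $\nu$, and let $\eta_1,\eta_2$ lie on its sonic circle. Put $k_i=k(\eta_i)$ and $\kappa=\frac12|\eta_1-\eta_2|^2$. For $\hat X\in\mathcal P$ define the \emph{phases} $\lambda_i=-\ip{k_i}{\hat X}$. Take \emph{profiles} $b_i(\lambda)$ that vanish for $\lambda\ll0$ and equal constants $\beta_i$ for $\lambda\gg0$. The surface
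\begin{equation}\label{eq:cross}
X=\hat X+\sum_{i=1,2}\Bigl(\nu\int_{-\infty}^{\lambda_i}b_i+\frac{k_i}2\int_{-\infty}^{\lambda_i}b_i^2\Bigr)
\end{equation}
is a form of the classical two-wave solution \cite{BC}. Where $\kappa b_1b_2<2$ it is time-like and minimal, with normal
\begin{equation}\label{eq:crossnormal}
\frac{(1+\frac12\kappa b_1b_2)\nu+b_1k_1+b_2k_2}{1-\frac12\kappa b_1b_2};
\end{equation}
see Appendix \ref{app:cross}. For $b_2=0$ we call it a \emph{plane front} with \emph{focus} $\eta_1$. Its phase is then $U_{\eta_1}$.

Suppose that the denominator in \eqref{eq:crossnormal}, and the $t$-component of the numerator, are positive at the four points of $\{0,\beta_1\}\times\{0,\beta_2\}$. We then call the crossing \emph{nondegenerate}. Both quantities are affine in each $b_i$, so for monotone profiles they are positive everywhere, and the density is monotone in each phase. The projection $\Pi X$ is then a proper local diffeomorphism, so the surface is an entire graph. For small profiles the surface is likewise an entire graph, uniformly as $\kappa\to0$.

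With $0\in\mathcal P$ and $b_i=\beta_i\mathbf 1_{\{\lambda>0\}}$ we obtain \emph{shocks} and their crossings. As limits of smooth solutions, they satisfy \eqref{eq:euler}, and \eqref{eq:energy} with equality. In the $\xi$-plane a shock is tangent, at its focus $\eta$, to the sonic circles of both adjacent states. The side $U_\eta<0$, away from the circles, is \emph{ahead} of it.

\subsection{Regular Riemann data}
The one-dimensional Riemann problem across a ray is solved by two shocks, provided the two sides approach each other with relative speed less than the sum of their sound speeds. We allow shocks of zero strength. So $2N$ shocks come in from infinity in the $\xi$-plane, each running toward its focus. When two of them meet, we continue them by \eqref{eq:cross}. This creates one new constant state, behind both. The regions of constant state are called \emph{cells}.

\begin{defn}\label{def:regular}
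The Riemann data are \emph{regular} if the following hold.
\begin{enumerate}
\item The one-dimensional problems are solvable, and there are finitely many crossings. Each is a nondegenerate crossing of two shocks that have the same state ahead and have not reached their foci.
\item The cells fill the complement of a bounded convex open set $\Omega$, and $|\xi-v|>c$ outside $\overline\Omega$.
\item The curve $\Gamma=\partial\Omega$ is $C^1$ and consists of arcs of the sonic circles of the adjacent cells. The endpoints of the arcs, called \emph{junctions}, are the foci at which the last shocks end.
\end{enumerate}
\end{defn}

At most two shocks end at a junction, one from each side, and they have the same state ahead. We write $\rho_{\min}$ for the least density of a cell.

\begin{lem}\label{lem:small}
For fixed rays, Riemann data close to a constant state are regular.
\end{lem}
\begin{proof}
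For constant data the shocks are $2N$ half-lines tangent to one circle. Exactly two tangents pass through each exterior point, so all crossings are binary and transversal. The endpoints are distinct, except that shocks from opposite rays end in pairs at the same point, arriving from opposite sides.

The states and foci depend continuously on the data, by \eqref{eq:crossnormal}. So the pattern persists away from these double points. Near a double point the two shocks either reach their foci without crossing, or cross once. In the second case \eqref{eq:cross} is uniformly close to the identity, and maps the old foci to the new ones.

The sonic circles of neighboring cells are tangent at the junctions. Their arcs thus form a closed $C^1$ curve of positive curvature close to the circle, and it is convex. Finally, $u=\frac12t(c^2-|\xi-v|^2)$ vanishes on this curve and decreases radially outside it.
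\end{proof}

\begin{rmk}[A large example]
Take three equal sectors with $\rho=1$, and velocity of size $a$ pointing outward along each bisector. For $0\le a<4/3$ there is one crossing in each sector, with $\kappa=1/2$ and $\beta_1=\beta_2=\beta=(1+\sqrt3a/2)^{-1}-1$, and the data are regular. The density behind the crossing is $(4+8\beta+\beta^2)/(4-\beta^2)$, which tends to $0$ as $a\to4/3$.
\end{rmk}

\subsection{The subsonic region}
In $\Omega$ we set $\bg=\frac t2(W(\xi)^2+|\xi|^2)$. Then \eqref{eq:membrane} becomes
\begin{equation}\label{eq:lin}
\Delta W-\frac{W_iW_jW_{ij}}{1+|\nabla W|^2}+\frac2W=0,\quad W>0\ \text{ in }\Omega,\qquad W=0\ \text{ on }\Gamma .
\end{equation}
We use the following result, which builds on work of Lin \cite{Lin}.

\begin{thm}[{\cite[Theorem 3.1]{HSW}}]\label{thm:HSW}
On a bounded convex domain, \eqref{eq:lin} has a unique solution in $C(\overline\Omega)\cap C^\infty(\Omega)$, and this solution is concave.
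\end{thm}

Inside the future light cone of the origin, write
\[
X=\tau p,\qquad \tau=e^\sigma,\qquad p=\frac1w\Bigl(1,\ \xi,\ \frac{|\xi|^2+w^2}2\Bigr).
\]
Then $(\xi,w)$ are upper half-space coordinates on the hyperboloid $\mathbb H^3=\{\ip pp=-1\}$, and $t=\tau/w$, $u=\tau w/2$. The graph of $\bg$ over the subsonic region is the cone over the minimal surface $\Sigma=\{w=W(\xi)\}\subset\mathbb H^3$.

For functions on $\Sigma$, the symbols $\nabla$ and $\Delta$ refer to the induced metric. Let $A$ be the second fundamental form, $\nu_\bg$ the normal, and $h=\rho_\bg$ its $t$-component. Minimality gives the standard identities
\begin{equation}\label{eq:jacobi}
\Delta p=2p,\qquad H\nu_\bg=0,\qquad\text{where } H:=-\Delta-|A|^2 .
\end{equation}
If $k$ is future null and $\ell=-\ip kp$, then $\Delta\ell=2\ell$ and $|\nabla\ell|\le\ell$. Since $k=e$ gives $\ell=1/w$, we get
\begin{equation}\label{eq:barriers}
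(\Delta-2)\ell^{-2}\le0,\qquad \Delta w^{1/2}\le-\tfrac14w^{1/2}.
\end{equation}

At a point $\xi_0\in\Gamma$ we use coordinates $\xi-\xi_0=(y,y_\perp)$, with $y_\perp$ along the inner normal. Let $r$ be the Euclidean distance from $(\xi,w)$ to the set of junctions, and $\nu_{\rm arc}$ the state of the arc nearest to $\xi$.

\begin{lem}\label{lem:sigma}\leavevmode
\begin{enumerate}
\item[(i)] Near $\xi_0$, the surface $\Sigma$ is a graph $y_\perp=g(y,w)$ with
\[
0\le g\lesssim y^2+w^2,\qquad |Dg|\lesssim|y|+w,\qquad |D^jg|\lesssim w^{2-j}\quad(j\ge2).
\]
In particular $\Sigma$ has bounded geometry and a uniform tubular neighborhood, and $|\nabla^jA|\lesssim w$.
\item[(ii)] $\nu_\bg$ is bounded with all its derivatives, and $|\nabla^j(\nu_\bg-\nu_{\rm arc})|\lesssim w/r$ near $\Gamma$.
\item[(iii)] At a junction let $\rho_\pm$ be the densities of the arcs in $\pm y>0$, and let $\tan\theta=y/w$. As $w\to0$, the function $h$ converges smoothly, locally uniformly in $\theta$, to $\mathcal D_\infty:=\rho_-+(\rho_+-\rho_-)(\frac12+\frac\theta\pi)$.
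\item[(iv)] $h\ge\rho_{\min}$, and $H$ is bounded below by a positive constant on $L^2(\Sigma)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The set $\Omega$ lies in $\{y_\perp>0\}$ and contains a disc of fixed radius tangent to $\Gamma$ at $\xi_0$. By the maximum principle, $W$ lies above the hemisphere over that disc. The region under $W$ is convex. So $\Sigma$ is locally the graph of a convex function $g$ satisfying the first bound, and convexity gives the second. The function $g$ solves the scale-invariant equation
\[
g_{ii}-\frac{g_ig_jg_{ij}}{1+|Dg|^2}-\frac{2g_w}w=0 .
\]
Interior estimates at scale $w$ give the third bound for $|y|\le w$. Moving $\xi_0$ gives it for the other values of $y$.

(ii) We have $v=\xi+W\nabla W$ and $hW=(1+|\nabla W|^2)^{-1/2}$. The last quantity is the vertical component of the Euclidean unit normal, which is $O(w)$ by (i). So $h$ and $hW|\nabla W|$ are bounded. Since $|v|^2-c^2=|\xi|^2+2W\xi\cdot\nabla W-W^2$, the vector $\nu_\bg$ is bounded. By \eqref{eq:jacobi}, so are its derivatives.

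Let $\xi_0$ be at distance at least $2R$ from the junctions, with $R$ small. Let $\eta_\pm\in\Gamma$ be the points at distance $R$ from $\xi_0$. The function $\varphi=\ip{\nu_{\rm arc}}p$ solves $\Delta\varphi=2\varphi$. By (i), $|\varphi|\lesssim w$ in the half-ball of radius $R$ about $\xi_0$. By \eqref{eq:barriers},
\[
R^3\sum_\pm\frac{w^2}{(|\xi-\eta_\pm|^2+w^2)^2}
\]
is a supersolution. Where $\Sigma$ meets the boundary of the half-ball, $\min_\pm|\xi-\eta_\pm|\lesssim w$, so the supersolution is $\gtrsim w$ there. Hence $|\varphi|\lesssim w^2/R$ in the half-ball of radius $R/2$, and interior estimates give the same bound for $\nabla\varphi$. Now
\[
\nu_{\rm arc}=-\varphi p+\nabla\varphi+(1+\varphi^2-|\nabla\varphi|^2)^{1/2}\nu_\bg ,
\]
where the root is positive because both normals point into $\Omega$. The vector $p$ and the unit tangent vectors have Cartesian components $O(1/w)$. So $|\nu_\bg-\nu_{\rm arc}|\lesssim w/R$. The derivative bounds follow from \eqref{eq:jacobi}. For $r\lesssim w$ there is nothing more to prove.

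(iii) Dilate about the junction. By (i) and (ii), every limit of $h$ is a bounded harmonic function on the half-plane $\{w>0\}$ with boundary values $\rho_\pm$. So it is $\mathcal D_\infty$.

(iv) The function $h$ is superharmonic. By (ii) and (iii), its lower limit at each point of $\Gamma$ is at least $\rho_{\min}$. So $h\ge\rho_{\min}$. The second inequality in \eqref{eq:barriers} gives $-\Delta\ge\frac14$. Since $Hh=0$,
\[
\int\psi H\psi=\int h^2|\nabla(\psi/h)|^2\ge\frac{\rho_{\min}^2}{4\sup h^2}\int\psi^2 .\qedhere
\]
\end{proof}

By (ii), the state of $\bg$ is continuous across the arcs. So $\bg$ is an admissible flow, and it conserves energy. The constants in Lemma \ref{lem:sigma} are uniform for the data of Lemma \ref{lem:small}.

\section{Main analytic tools}\label{sec:tools}

\subsection{Generalized flows}
For a constant vector $Y$ define the current
\[
J_Y=c\,\Pi\bigl(Y-\ip Y\nu\nu\bigr).
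\]
For $Y=e$, $-\partial_{x^i}$ and $\partial_t$ these are the currents of mass, momentum and energy. So \eqref{eq:euler}--\eqref{eq:energy} say that $\Div_{t,x}J_Y\le0$ whenever $Y^t\ge0$.

Fix regular Riemann data and a bound. Take a sequence as in Theorem \ref{thm:weak}(a), normalized by $\Phi^n(0,0)=0$. Along a subsequence, $\Phi^n\to\Phi$ locally uniformly and the states generate a Young measure $\mu$. We call $(\Phi,\mu)$ a \emph{generalized flow}, and denote the set of these by $\mathfrak F$. This set is invariant under $\Phi\mapsto\lambda^{-1}\Phi(\lambda\,\cdot)$. By a diagonal argument it is also sequentially compact.

A bar denotes the average with respect to $\mu$. Under a bar, $\partial\Phi$ means the function $(\frac12(c^2-|v|^2),v)$ of the state. The averaged balance laws hold, with the Riemann data as initial data. Moreover
\begin{equation}\label{eq:divcurl}
\overline{J_Y\cdot\partial\Phi}=\overline{J_Y}\cdot\partial\Phi\qquad\text{a.e.}
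\end{equation}
This is the simplest case of the div--curl lemma \cite{Tartar}. The distributions $\Div J_Y^n$ are locally bounded measures, and we test them with a cutoff times $\Phi^n-\Phi$. By \eqref{eq:divcurl}, when we test a balance law with a function of $X=(t,x,\Phi)$, we may apply the chain rule under the bar.

\begin{lem}\label{lem:transport}
Let $F$ be nondecreasing along future causal curves, and $C^1$ where $F<0$. Let $\mathcal O$ be a region of space-time. Suppose that $\varphi=\mathbf 1_{\mathcal O}\max(-F(X),0)$ is Lipschitz, vanishes at $t=0$, and has bounded support on bounded time intervals. Then $\varphi=0$.
\end{lem}
\begin{proof}
The lift of $\partial_t+v\cdot\nabla$ to the graph is future time-like. Testing the mass equation with $\varphi$ therefore shows that $\int\bar\rho\varphi\,\D x$ is nonincreasing.
\end{proof}

\subsection{A relative energy current}
Fix a state $\nu_*$ and a future unit time-like vector $Y$ orthogonal to it. With $\omega=\nu-\nu_*$, define
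\begin{equation}\label{eq:Z}
Z=\bigl(Y-\ip Y\nu\nu\bigr)+\bigl(\ip Y\nu\nu_*-\ip{\nu_*}\nu Y\bigr)=\tfrac12\ip\omega\omega Y-\ip Y\omega\omega .
\end{equation}

\begin{lem}\label{lem:Z}
The vector $Z$ is tangent to the graph. It is future causal, and it vanishes only if $\nu=\nu_*$. If $\omega$ is a multiple of a null vector, then $Z$ is a multiple of the same vector. For compactly supported Lipschitz $\varphi\ge0$,
\begin{equation}\label{eq:relen}
\iint\overline{c\,\Pi Z}\cdot\partial\varphi\,\D x\,\D t+\int_{t=0}cZ^t\varphi\,\D x\ge0,
\end{equation}
and \eqref{eq:divcurl} holds for the current $c\,\Pi Z$.
\end{lem}
\begin{proof}
The algebraic claims follow from \eqref{eq:Z} and the identities
\[
\ip ZZ=-\tfrac14\ip\omega\omega^2,\qquad -\ip ZY=\tfrac12\ip\omega\omega+\ip Y\omega^2 ,
\]
of which the last is positive definite in $\omega$. Next,
\[
c\,\Pi Z-J_Y=(\Pi Y\cdot\partial\Phi-Y^z)\,\Pi\nu_*-(\Pi\nu_*\cdot\partial\Phi-\nu_*^z)\,\Pi Y .
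\]
This current is divergence-free for every $\Phi$, and its time component does not involve $\partial_t\Phi$. Both it and its contraction with $\partial\Phi$ are affine in $\partial\Phi$. The remaining claims follow.
\end{proof}

\subsection{Damped waves on \texorpdfstring{$\Sigma$}{Sigma}}
For functions of $(\sigma,p)\in\R\times\Sigma$ let
\[
L=\partial_\sigma^2+\partial_\sigma+H,\qquad \|\psi\|_m=\|\psi\|_{H^m(\Sigma)}+\|\partial_\sigma\psi\|_{H^{m-1}(\Sigma)},
\]
and write $\partial=(\partial_\sigma,\nabla)$. The index $m$ is odd in what follows.

\begin{lem}\label{lem:damped}
There is $\gamma\in(0,\frac12)$ with the following property. Let $L\psi=B\psi+F$, where $B$ is a second-order operator with no $\partial_\sigma^2$ term and with small leading coefficients. Let $\varpi(\sigma)$ bound the coefficients of $B$ and their derivatives up to order $m$. Then, with $C=C(m)$,
\[
\|\psi(\sigma)\|_m\le Ce^{C\int_{\sigma_0}^\sigma\varpi}\Bigl(e^{-\gamma(\sigma-\sigma_0)}\|\psi(\sigma_0)\|_m+\int_{\sigma_0}^\sigma e^{-\gamma(\sigma-\sigma')}\|F(\sigma')\|_{H^{m-1}}\,\D\sigma'\Bigr).
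\]
Suppose that $\psi=\tau f$ with $f$ small in $C^1$, and that the coefficients are uniformly smooth functions of $(p,f,\partial f)$ vanishing at $(f,\partial f)=0$. Then one may take $\varpi=\sum_{j\le2}\|\partial^jf\|_{L^\infty}$ for every $m$.
\end{lem}
\begin{proof}
With $L^2$ norms, let
\[
\mathcal E[\psi]=\|\partial_\sigma\psi+\tfrac12\psi\|^2+\tfrac14\|\psi\|^2+\int\psi H\psi .
\]
If $L\psi=0$, then $\mathcal E'=-\|\partial_\sigma\psi\|^2-\int\psi H\psi$. By Lemma \ref{lem:sigma}(iv) this is at most $-2\gamma\mathcal E$ for some $\gamma>0$, and $\mathcal E\approx\|\psi\|_1^2$.

For $m=2l+1$, the operator $H^l$ commutes with $L$, and $\mathcal E[H^l\psi]\approx\|\psi\|_m^2$ by elliptic regularity. When $B\ne0$, add $\int B^{ij}\nabla_iH^l\psi\,\nabla_jH^l\psi$ to this energy, where $B^{ij}$ is the coefficient of $\nabla_i\nabla_j$. After integration by parts, all terms containing $B$ are $O(\varpi\|\psi\|_m^2)$, and Gr\"onwall's inequality applies. In the quasilinear case the commutators obey the same bound by the Moser inequalities, because $\|f\|_m\|\partial^j\psi\|_{L^\infty}\lesssim\varpi\|\psi\|_m$ for $j\le2$.
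\end{proof}

\section{The supersonic region}\label{sec:super}

\begin{prop}\label{prop:super}
Every generalized flow satisfies $\Phi=\bg$ and $\mu=\delta_{\nu_\bg}$ in $\{\xi\notin\overline\Omega\}$.
\end{prop}
\begin{proof}
Write $X$ and $X_\bg$ for the points of the two graphs over $(t,x)$. Let $\mathcal B$ be the closed set of points $X_\bg$, with $t\ge0$, such that the two flows do not agree in any neighborhood of $(t,x)$.

Given an ambient point $X_*$ with $t>0$ and $u<0$, let $\Theta=\ip{X-X_*}{X-X_*}$ in the chronological past of $X_*$, and $\Theta=0$ elsewhere. This function is nondecreasing along future causal curves. The past of $X_*$ meets a Lipschitz graph over $\{t\ge0\}$ in a bounded set. It misses the origin and the set $\{t>0,\ u\ge0\}$.

Call $X_0\in\mathcal B$ \emph{exposed} if it minimizes such a function $\Theta$ on $\mathcal B$, with $\Theta_0:=\Theta(X_0)<0$. If the proposition fails, an exposed point exists: take $X_*$ slightly to the future of a point of $\mathcal B$ with $t>0$ and $u<0$. We show that there are no exposed points.

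\emph{Step 1: localization.} Let $X_0$ be exposed. The flows agree where $\Theta(X_\bg)<\Theta_0$. They have the same potential on the closure of that set and at $t=0$, and in particular over $X_0$. Apply Lemma \ref{lem:transport} with $F=\Theta-\Theta_0$ and $\mathcal O=\{\Theta(X_\bg)\ge\Theta_0\}$. We find that $\Theta(X)\ge\Theta_0$ on $\mathcal O$. Set
\[
\vartheta(X)=\bigl(\epsilon+\Theta_0-\Theta(X)-|X-X_0|^2\bigr)_+^2 ,
\]
where $|\cdot|$ is the Euclidean norm. Near $X_0$ the gradient of $\Theta$ is time-like. So there, wherever $\vartheta>0$, its derivative along each nonzero future causal vector is negative.

Let $\zeta(t,x)\ge0$ be a cutoff with small support, equal to $1$ near $\Pi X_0$. On $\mathcal O$, the condition $\vartheta(X)>0$ forces $|X-X_0|^2<\epsilon$. So for small $\epsilon$, the flows agree wherever $\vartheta(X)\,\partial\zeta\ne0$.

\emph{Step 2: ahead of a shock.} Let $X_0$ lie in the interior of a shock, with $t>0$. Let $U$ be its phase and $\nu_*$ the state ahead. Use $\varphi=\zeta\,\vartheta(X)\min(U(X),0)^2$ in \eqref{eq:relen}. The term with $\partial\zeta$ vanishes, because where the flows agree, $U<0$ implies $\nu=\nu_*$. The other terms are nonpositive, since $Z$ is future causal. So they vanish too.

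It follows that near $\Pi X_0$ we have $\mu=\delta_{\nu_*}$ on the open set $\{U(X)<0\}$. Consider the half-ball ahead of the shock. The subset where $\Phi=\bg$ is nonempty and closed. It is also open, because $U(X)<0$ at its points. So the flows agree on the whole half-ball.

\emph{Step 3: behind shocks.} Let $\mathcal C$ be a cell, with state $\nu_*$, whose closure contains $X_0$. Suppose that near $X_0$ it is bounded only by $\{t=0\}$, or by one or two shocks that it lies behind, or not at all. Suppose also that near $X_0$ the flows agree outside $\mathcal C$.

In \eqref{eq:relen} use $\zeta\,\vartheta(X)$ times a cutoff that equals $1$ on $\mathcal C$ and falls to $0$ across layers of width $\epsilon'$ parallel to these shocks. In such a layer, $\nu-\nu_*$ is a multiple of the null generator of the shock. By Lemma \ref{lem:Z}, $\Pi Z$ is parallel to the layer, so it contributes nothing. The only exception is a set of volume $O(\epsilon'^2)$ where two layers meet, which contributes $O(\epsilon')$. The initial term is $O(\epsilon')$ as well. Letting $\epsilon'\to0$, we conclude as in Step 2 that the flows agree near $X_0$. This contradicts $X_0\in\mathcal B$.

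Steps 2 and 3 show that no exposed point lies in the interior of a cell, of a shock, or of an initial sector.

\emph{Step 4: crossings and initial rays.} So an exposed point $X_0$ lies on a line $\Lambda$ that is a crossing line or lies over an initial ray. Let $\mathcal C$ be the cell behind the two shocks that issue from $\Lambda$. Suppose $X_1\in\mathcal B$ is close to $X_0$, has $t>0$, and is not in $\overline{\mathcal C}$.

One of the shocks through $\Lambda$ has phase $U(X_1)<0$, while $U=0$ on $\Lambda$. So if $X_*'$ is slightly to the future of $X_1$, its past misses $\Lambda$. If $X'\in\mathcal B$ is in the past of $X_*'$, then
\[
\Theta_0\le\Theta(X')\le\Theta(X_*')+2\ip{X'-X_*'}{X_*'-X_*}\le\Theta(X_*')-C^{-1}|X'-X_*'| .
\]
So $X'$ is close to $X_0$. Hence $X_*'$ exposes a point near $X_0$ and off $\Lambda$, which we have excluded.

Thus near $X_0$ the flows agree outside $\mathcal C$, and Step 3 gives a contradiction.
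\end{proof}

\section{The monotonicity formula}\label{sec:mono}

Fix a generalized flow. We use the variables $s=\log t$ and $\xi$, and set $q=u/t$. By Proposition \ref{prop:super}, $q=0$ on $\Gamma$. Lemma \ref{lem:transport} with $F=u$ and $\mathcal O=\{\xi\in\Omega\}$ gives $q\ge0$ in $\Omega$. On $\R\times\Omega$ the function $q$ is bounded and Lipschitz, uniformly over $\mathfrak F$. Define the functions of the state
\[
V=v-\xi,\qquad \dot q=\tfrac12(c^2-|V|^2)-q,\qquad \mathsf E=\tfrac12\rho|V|^2+\tfrac12c .
\]
Then $\nabla q=\overline V$ and $\partial_sq=\overline{\dot q}$.

\subsection{Two identities}
\begin{lem}\label{lem:ident}
Let $F,G\in C^1([0,\infty))$ with $G\ge0$. In the sense of distributions in $s$,
\begin{align}
\frac\D{\D s}\int_\Omega\bar\rho F(q)&=\int_\Omega\Bigl[(\overline{\mathsf E}-\bar\rho q)F'(q)-2\bar\rho F(q)\Bigr]+|\Gamma|F(0),\label{eq:M}\\
\frac\D{\D s}\int_\Omega(\overline{\mathsf E}+\bar\rho q)G(q)&\le\int_\Omega\Bigl[G'(q)\,\overline{\rho\dot q^2}+\bigl(2qG'(q)+3G(q)\bigr)\overline{\rho\dot q}\Bigr].\label{eq:E}
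\end{align}
\end{lem}
\begin{proof}
Let $\mathsf P=c-\mathsf E=\rho(\dot q+q)$. In the new variables, \eqref{eq:euler} and \eqref{eq:energy} give the averaged forms of
\[
\partial_s\rho+\Div(\rho V)+2\rho=0,\qquad \partial_s\mathsf E-\Div(\mathsf PV)+\mathsf E-3\mathsf P\le0 .
\]
Test these with $F(q)$ and $G(q)$, times cutoffs that approximate $\mathbf 1_\Omega$ from outside. Outside $\Omega$ the flow is known. Its traces on $\Gamma$ are $\mathsf P=0$ and $\rho V=$ the inner unit normal.

Since $\rho(\dot q+|V|^2)=\mathsf E-\rho q$, the first equation and \eqref{eq:divcurl} give \eqref{eq:M}. Since $\dot q=c\mathsf P-q$ and $|V|^2=c^2-2c\mathsf P$, we have $\mathsf E\dot q-\mathsf P|V|^2=c\mathsf P^2-\mathsf Eq$. So the second gives
\[
\frac\D{\D s}\int_\Omega\overline{\mathsf E}G\le\int_\Omega\Bigl[G'\,\overline{c\mathsf P^2}+3G\,\overline{\mathsf P}-(qG)'\,\overline{\mathsf E}\Bigr].
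\]
Add \eqref{eq:M} with $F=qG$ and insert $\mathsf P=\rho(\dot q+q)$ to get \eqref{eq:E}.
\end{proof}

Take $F=-\delta e^{-q/\delta}$ in \eqref{eq:M} and integrate against a bump function in $s$. All terms except $\overline{\mathsf E}F'$ are $O(\delta)$, and $\mathsf E\ge c/2$. Hence, uniformly in $s_0$ and over $\mathfrak F$,
\begin{equation}\label{eq:thin}
\bigl|\{(s,\xi)\in[s_0,s_0+1]\times\Omega:\ q<\delta\}\bigr|\lesssim\delta .
\end{equation}
In particular $q>0$ almost everywhere, and $q^{-1/2}$ is uniformly integrable on these slabs. So
\[
I(s)=\int_\Omega\bar\rho\,q^{-1/2}\,\D\xi
\]
is bounded in $L^1([s_0,s_0+1])$. Its integral against a test function is continuous on $\mathfrak F$.

\begin{prop}[Monotonicity]\label{prop:mono}
In the sense of distributions,
\[
(I'+I)'\ge\frac34\int_\Omega\overline{\rho\dot q^2}\,q^{-5/2}\,\D\xi .
\]
\end{prop}
\begin{proof}
Take $G=(q+\delta)^{-3/2}$, and let $I_\delta=\int_\Omega\bar\rho(q+\delta)^{-1/2}$. Identity \eqref{eq:M} with $F=-2(q+\delta)^{-1/2}$ gives
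\[
\int_\Omega(\overline{\mathsf E}+\bar\rho q)G-2|\Gamma|\delta^{-1/2}=-2I_\delta'-4I_\delta+2\int_\Omega\bar\rho qG .
\]
As $\delta\to0$, the right side tends to $-2(I'+I)$ in distributions, by dominated convergence. The integrand on the right of \eqref{eq:E} is the average of
\[
\tfrac32\rho\,(q+\delta)^{-5/2}(2\delta\dot q-\dot q^2)\le\tfrac32\rho\,(q+\delta)^{-5/2}\bigl(\epsilon^{-1}\delta^2-(1-\epsilon)\dot q^2\bigr).
\]
By \eqref{eq:thin}, the integral of $\delta^2(q+\delta)^{-5/2}$ over a slab is $O(\delta^{1/2})$. Let $\delta\to0$ and then $\epsilon\to0$.
\end{proof}

\subsection{Rigidity}
\begin{lem}\label{lem:rigid}
If $\overline{\dot q^2}=0$ almost everywhere in $\R\times\Omega$, then the generalized flow is $(\bg,\delta_{\nu_\bg})$.
\end{lem}
\begin{proof}
In this case $q$ is independent of $s$, and $\rho V=V/\sqrt{2q+|V|^2}$ on the support of $\mu$. For $q>0$ this is a strictly monotone function of $V$. Relation \eqref{eq:divcurl} for the mass current reads $\overline{\rho V\cdot V}=\overline{\rho V}\cdot\overline V$. So $\mu$ is a Dirac mass almost everywhere.

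Thus $q$ is a Lipschitz weak solution of $\Div(\rho\nabla q)=-2\rho$, where $\rho=(2q+|\nabla q|^2)^{-1/2}$ is bounded above and below. The strong maximum principle gives $q>0$ in $\Omega$, and elliptic regularity makes $q$ smooth. So $\sqrt{2q}$ solves \eqref{eq:lin}, and it equals $W$ by Theorem \ref{thm:HSW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Take any generalized flow. The function $I'+I$ is nondecreasing and has bounded smooth averages. So it has finite limits at $\pm\infty$, and Proposition \ref{prop:mono} gives $\iint_{\R\times\Omega}\overline{\dot q^2}<\infty$.

Translate the flow in $s$ by amounts tending to $+\infty$, or to $-\infty$. Every limit of the translates lies in $\mathfrak F$ and has $\overline{\dot q^2}=0$. By Lemma \ref{lem:rigid} it is $\bg$. So both limits of $I'+I$ equal the value of $I$ for $\bg$, and $I'+I$ is constant. By Proposition \ref{prop:mono} and Lemma \ref{lem:rigid}, the flow itself is $\bg$.

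Hence the sequence in (a) converges in $L^1_{\rm loc}$ of space-time. Now let $t_n\to t$. By \eqref{eq:euler}, $(\rho^n,\rho^nv^n)(t_n)$ converges weakly to the value for $\bg$ at time $t$. Since $\bg$ conserves energy, \eqref{eq:energy} gives
\[
\limsup_n\int E^n(t_n)\varphi\le\int E_\bg(t)\varphi
\]
for each test function $\varphi\ge0$. The energy is a uniformly convex function of $(\rho,\rho v)$ on compact sets of states, so the convergence is strong. This proves (a).

For (b), apply (a) at time $1$ to $\lambda_n^{-1}\Phi(\lambda_n\,\cdot)$, for any sequence $\lambda_n\to\infty$.
\end{proof}

\section{Smooth fronts and the perturbed system}\label{sec:pert}

We turn to Theorem \ref{thm:smooth}. We use local existence, Cauchy stability and finite speed of propagation for data with bounded derivatives \cite{Kato}. Two cases are treated together.

\emph{Case S.} For part (a), it suffices to take a sequence of smoothed data that converges to the constant state in every $C^m(\R^2)$, and to treat all its late members. All constants will be uniform along the sequence. In each half-strip the data are one-dimensional. In mass coordinates, the Riemann invariants of the one-dimensional problem travel with speeds $\pm1$. So after a fixed time its solution consists of two plane fronts, whose profiles tend to zero along the sequence.

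\emph{Case L.} For part (b), replace each shock that comes from infinity by a plane front with a smooth monotone profile. Choose it with $\int(b-\beta\mathbf 1_{\{\lambda>0\}})=0$, so that the hyperplanes on its two sides are unchanged.

\subsection{The exterior solution}
\begin{lem}\label{lem:ext}
For some $T$ and $D$, these $2N$ fronts extend from spatial infinity to a smooth solution $\Phi^e$ on $\mathcal U=\{t\ge T,\ \dist(x,t\Omega)\ge D\}$ with the following properties.
\begin{enumerate}
\item[(i)] $\Phi^e-\bg$ is bounded, and so are $\rho$, $1/\rho$, $v$ and their derivatives. The state is that of $\bg$, except within a bounded distance of the shocks.
\item[(ii)] Near each point, the graph has the form \eqref{eq:cross}, where $\nu$ is the state of a cell within bounded distance, and each front is either absent or has bounded phase.
\item[(iii)] In Case L, near a junction $\eta$, the density on the side $\pm y>0$ is a monotone function $\varrho_\pm(U_\eta)$. It runs from the density ahead to $\rho_\pm$.
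\end{enumerate}
\end{lem}
\begin{proof}
Treat the crossings in the order in which they were created. At each one, the two incoming fronts have the same hyperplane ahead. Formula \eqref{eq:cross} continues them. It defines the two outgoing fronts and the hyperplane of the new cell, and it differs by a bounded function from its version with shocks. Parts of the pattern that are not adjacent separate linearly in $t$. So for large $t$ these solutions fit together.

We continue each final front up to the line normal to $t\Gamma$ at its junction, and omit it beyond that line. If $D$ is large, the points of $\mathcal U$ near this line are ahead of the front. So the result is a smooth solution on $\mathcal U$.

In Case S we must check uniformity near the double points of Lemma \ref{lem:small}. In a fixed neighborhood of such a point in the $\xi$-plane, use the single formula \eqref{eq:cross} for both fronts, and omit each front beyond the normal line at its own junction. The formula is uniform as $\kappa\to0$, so $T$, $D$ and all bounds are uniform. Properties (i)--(iii) follow from the construction.
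\end{proof}

Add a large constant to the potential. By (i), we can arrange that $u\ge9$ on the lateral boundary of $\mathcal U$, and that $\varrho_\pm(U)$ is constant for $U\le9$. In Case S the true solution exists up to time $T$, when it equals $\Phi^e$ outside a fixed compact set. We arrange that $u\ge9$ on that set too.

Since $u$ is nondecreasing along causal curves, $\{u\le8\}$ is a domain of dependence for $\Phi^e$. So the solution is known there, and it remains to construct it where $u\ge3$.

\subsection{The gauge choice}
We look for a normal graph over the cone,
\begin{equation}\label{eq:gauge}
X(\sigma,p)=\tau\bigl(p\cosh f+\nu_\bg(p)\sinh f\bigr),\qquad \psi=\tau f .
\end{equation}
Let $\uu=\tau w(p)/2$. If $f$ is small, then $u=\uu\,(1+O(f))$ on the graph.

\begin{lem}\label{lem:collar}
For large $\sigma$, over the collar $1\le\uu\le6$, the graph of $\Phi^e$ is a single normal graph $f^e$. If $\nu^e$ is its normal, then
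\[
|\partial^jf^e|\lesssim\tau^{-1},\qquad |\partial^j(\nu^e-\nu_\bg)|\lesssim w/r .
\]
\end{lem}
\begin{proof}
Take a point of the graph with $\frac12\le u\le8$ and $t$ large. Let $w_0=t^{-1/2}$, so that $w\approx w_0\approx\tau^{-1}$. On the graph of $\bg$ outside the cone, $-u\gtrsim\dist(x,t\Gamma)$, and the two are comparable near $\Gamma$. By Lemma \ref{lem:ext}(i), $\xi$ is within $O(w_0^2)$ of a point $\xi_0\in\Gamma$.

By \eqref{eq:null}, $u/t=-\frac12|\xi-\eta|^2$ on a shock with focus $\eta$. This quantity increases along the shock and along its continuations. So if a shock passes within $O(w_0^2)$ of $\xi$, then its focus, and the junction to which it leads, are within $O(w_0)$ of $\xi_0$. This has two consequences. First, $\nu^e=\nu_{\rm arc}$ unless $r\lesssim w$. Second, the state $\nu$ of Lemma \ref{lem:ext}(ii) differs from $\nu_{\rm arc}$ by a bounded combination of vectors $k(\eta)$ with $|\eta-\xi_0|\lesssim w_0$. By \eqref{eq:null} again, the fronts with bounded phase also have their foci within $O(w_0)$ of $\xi_0$.

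Move $\xi_0$ to $0$ by the Galilean isometry $(t,x,z)\mapsto(t,\ x-t\xi_0,\ z-\xi_0\cdot x+\frac12t|\xi_0|^2)$. Then apply $S(t,x,z)=(w_0^2t,w_0x,z)$. The map $S/w_0$ is a Lorentz transformation. It acts on $\mathbb H^3$ by $(\xi,w)\mapsto(\xi,w)/w_0$. It sends $k(\eta)$ to $w_0k(\eta/w_0)$, and $\nu_{\rm arc}$ to $\partial_{y_\perp}+O(w_0)$. The map $S$ preserves $u$ and the phases, and it translates $\sigma$.

After this rescaling, the hyperplane $\mathcal P$ in \eqref{eq:cross} is locally within $O(w_0)$ of $\{y_\perp=0\}$, and the sum in \eqref{eq:cross} is $O(w_0)$ with all derivatives. So the surface is locally a graph $y_\perp=g^e(\sigma,y,w)$, with $g^e=O(w_0)$ in every $C^j$. There is exactly one sheet. Indeed, for fixed $t$ and $y$, the function $u$ runs from $-\infty$ to at least $9$ along the inner normal direction, and its derivative is positive wherever $\frac12\le u\le8$.

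By Lemma \ref{lem:sigma}(i), the rescaled $\Sigma$ is a graph with the same bounds. The implicit function theorem gives the estimate for $f^e$. The phases have bounded derivatives in the rescaled variables, so by \eqref{eq:crossnormal} the same holds for $\nu^e$. Together with Lemma \ref{lem:sigma}(ii), this gives the second estimate.
\end{proof}

\subsection{The bootstrap}
By Appendix \ref{app:EL}, the graph \eqref{eq:gauge} is minimal exactly when
\[
\mathcal M(\psi):=L\psi-B(f)\psi=0,
\]
where $B(f)$ is a quasilinear operator as in Lemma \ref{lem:damped}.

Let $\chi_1(\uu)$ be a smooth cutoff that vanishes for $\uu\le1$ and equals $1$ for $\uu\ge2$. On $\{\uu\le6\}$ set $\psi^e=\chi_1\tau f^e$ and $F^e=\mathcal M(\psi^e)$. Then $F^e$ is supported in $1\le\uu\le2$, and we extend it by zero. At time $\sigma$, the subset $\{\uu\ge1\}$ of $\Sigma$ has area $O(\tau)$. So Lemma \ref{lem:collar} gives $\|F^e\|_{H^m}\lesssim_m\tau^{1/2}$, and likewise for its $\sigma$-derivatives.

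\begin{prop}\label{prop:boot}
Given $C_0$, let $\sigma_0=\log\tau_0$ be large. Take smooth data at $\sigma_0$ that agree with those of $\psi^e$ on $\{\uu\le5\}$ and satisfy $\|\psi(\sigma_0)\|_5\le C_0\tau_0^{1/2}$. Then $\mathcal M(\psi)=F^e$ has a smooth solution for all $\sigma\ge\sigma_0$, and
\[
\|\psi(\sigma)\|_m\lesssim_m\|\psi(\sigma_0)\|_m+\tau^{1/2}.
\]
It equals $\psi^e$ on $\{\uu\le4\}$. So its graph is minimal over $\{\uu>2\}$ and continues that of $\Phi^e$.
\end{prop}
\begin{proof}
Assume $\|\psi\|_5\le C_1\tau^{1/2}$ on $[\sigma_0,\sigma_1]$. By Sobolev embedding and the equation, $\varpi\lesssim C_1\tau^{-1/2}$. So $\int\varpi\le1$ if $\sigma_0$ is large. Lemma \ref{lem:damped} then gives $\|\psi\|_5\le C(C_0+1)\tau^{1/2}$, with $C$ independent of $C_1$. This improves the assumption when $C_1$ is large, so the solution is global. The same lemma gives the bounds for higher $m$.

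On the graph of $\psi^e$, the set $\{u\le4.5\}$ is a domain of dependence. So $\psi=\psi^e$ there, by uniqueness.
\end{proof}

\section{Controlling the density}\label{sec:density}

Proposition \ref{prop:boot} gives $f=O(\tau^{-1/2})$ with all derivatives. This does not yet control $\rho$, because the frame adapted to $\Sigma$ has Cartesian size $1/w$, which is as large as $\tau$.

\subsection{The normal is bounded}
On a time-like minimal hypersurface with second fundamental form $\mathit{II}$, each component of the normal solves $\Box\nu+|\mathit{II}|^2\nu=0$. Over $\{\uu>2\}$ this reads $L\nu=B'\nu$, where $B'$ has no $\partial_\sigma^2$ term. Its coefficients are smooth functions of $p$ and $\partial^{\le2}f$ that vanish with $f$. So they are $O(\tau^{-1/2})$ in every $H^m$.

Let $\chi(\uu)$ be a smooth cutoff that vanishes for $\uu\le2$ and equals $1$ for $\uu\ge3$. Put $\mathcal R=\chi\,(\nu-\nu_\bg)$. Since $L\nu_\bg=0$,
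\[
(L-B')\mathcal R=[L-B',\chi](\nu^e-\nu_\bg)+\chi B'\nu_\bg .
\]
By Lemma \ref{lem:collar}, the first term is $O(w/r)$ with all derivatives. The $L^2$ norm of $w/r$ on the collar is bounded uniformly in $\sigma$. So Lemma \ref{lem:damped} gives $\|\mathcal R\|_m\lesssim_m1$. Thus $\nu$ is bounded, with all its derivatives in $(\sigma,p)$. For the $t$-component we get
\begin{equation}\label{eq:R}
L\mathcal R^t=[L,\chi](\rho^e-h)+O(\tau^{-1/2})\qquad\text{in every }H^m .
\end{equation}
It remains to bound $\rho$ from below.

\subsection{Small amplitude}
In Case S, fix a large $\sigma_0$. The part of $\{\tau\le2\tau_0\}$ where $u\ge\frac12$ lies in a bounded time interval. By Cauchy stability, the solutions converge there to a hyperplane. By comparison with hemispheres and Lemma \ref{lem:sigma}, $\Sigma$ converges locally smoothly to a hemisphere. The cone over this hemisphere is parallel to the limit hyperplane, at a fixed distance from it.

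So for late members of the sequence, the solution near $\sigma_0$ is a normal graph with $\psi=O(1)$ in each $C^j$, with bounds independent of $\sigma_0$. After multiplication by $\chi_1$, its data satisfy the hypotheses of Proposition \ref{prop:boot}.

Let $\rho_*$ be the density of the constant state. Then $\rho^e\to\rho_*$ uniformly along the sequence. Also $h\to\rho_*$ uniformly. Indeed, its boundary values converge, and $|\Delta h|=|A|^2h\le o(1)\,w^{1/2}$, so we can use the barrier $w^{1/2}$ of \eqref{eq:barriers}. The commutator in \eqref{eq:R} is therefore both $o(1)$ and $O(w/r)$. So it tends to zero in $H^m$, uniformly in $\sigma$. The data of $\mathcal R^t$ at $\sigma_0$ tend to zero as well. Lemma \ref{lem:damped} now gives
\[
\sup_{\sigma\ge\sigma_0,\ \uu\ge3}|\rho-\rho_*|\le C\tau_0^{-1/2}+o(1),
\]
with $C$ independent of $\sigma_0$. Choose $\sigma_0$ large. Then $\rho\ge\rho_*/2$ for all late members.

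\subsection{Large amplitude: the diffraction profile}
In Case L, apply Proposition \ref{prop:boot} to the data of $\psi^e$, cut off between $\uu=5$ and $\uu=6$.

\begin{prop}\label{prop:fresnel}
We have $\liminf_{\sigma\to\infty}\inf_{\uu\ge3}\rho\ge\rho_{\min}$.
\end{prop}
\begin{proof}
Near a junction $\eta$, use $(y,w)$ as coordinates on $\Sigma$. Let $\tan\theta=y/w$ and $\UU=\uu/\cos^2\theta$. Define
\begin{gather*}
Q(a)=\sqrt a\int_0^\infty(\varrho_+-\varrho_-)'(a-a')\,\frac{\D a'}{\sqrt{a'}},\\
\mathcal D=\varrho_-(\UU)+\frac1\pi\int_{-\pi/2}^\theta Q(\UU\cos^2\theta')\,\D\theta' .
\end{gather*}
This is the classical wave diffracted by a half-plane \cite{Friedlander}. Appendix \ref{app:fresnel} verifies the following facts.
\begin{enumerate}
\item $L_*\mathcal D=L_*\mathcal D_\infty=0$, where $L_*=\partial_\sigma^2+\partial_\sigma-w^2(\partial_y^2+\partial_w^2)$.
\item $\mathcal D=\varrho_\pm(\UU)$ for $\uu\le9$ and $\pm\theta\ge0$.
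\item $|\partial^j(\mathcal D-\mathcal D_\infty)|\lesssim\UU^{-1/2}$ for $\uu\ge2$.
\item $\mathcal D\ge\rho_{\min}$, provided at most one of $\varrho_\pm$ decreases. This is the hypothesis of part (b).
\end{enumerate}
Let $\zeta_\eta$ be a fixed cutoff to a small Euclidean neighborhood of $\eta$, and set
\[
\mathcal K=\sum_\eta\zeta_\eta\,\chi\,(\mathcal D-\mathcal D_\infty).
\]
We claim that $L(\mathcal R^t-\mathcal K)\to0$ in every $H^m$ as $\sigma\to\infty$.

Away from the junctions, the commutator in \eqref{eq:R} is $O(\tau^{-1})$ on a set of area $O(\tau)$, so its norm tends to zero. Near a junction we use dominated convergence in the variables $(\uu,\theta)$. The area element is comparable to $\D(\tan\theta)\,\D\uu/\uu$, and $\UU^{-1/2}$ is square integrable on $\{\uu\ge2\}$. For fixed $(\uu,\theta)$ we have $r\to0$ as $\sigma\to\infty$. By Lemma \ref{lem:sigma}(i), the coefficients of $L-L_*$ and of $[L,\zeta_\eta]$ are $O(r)$. So (1) and (3) give
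\[
L\mathcal K=\sum_\eta\zeta_\eta[L,\chi](\mathcal D-\mathcal D_\infty)+o(1)\qquad\text{in }H^m .
\]

On the collar, $\rho^e=\varrho_\pm(U_\eta)$, where by \eqref{eq:gauge}
\[
U_\eta=\tau\cosh f^e\;\frac{|\xi-\eta|^2+w^2}{2w}-\tau\sinh f^e\,\ip{k(\eta)}{\nu_\bg}.
\]
Here $(\xi,w)$ are the coordinates of $p$. We have $\ip{k(\eta)}{\nu_\bg}=O(r)$, because $k(\eta)-wp=O(r)$ and $\ip p{\nu_\bg}=0$. So $U_\eta\to\UU$ for fixed $(\uu,\theta)$. By (2) and Lemma \ref{lem:sigma}(iii), $\rho^e-h\to\mathcal D-\mathcal D_\infty$ on the collar. By Lemma \ref{lem:collar}, the convergence is locally smooth and is dominated by $C\cos\theta$. With \eqref{eq:R}, this proves the claim.

By Lemma \ref{lem:damped}, $\rho=h+\mathcal K+o(1)$ uniformly on $\{\uu\ge3\}$. Where $\UU$ is large, or outside the cutoffs, $\mathcal K$ is small and $h\ge\rho_{\min}$. Where $\UU$ is bounded, $h\to\mathcal D_\infty$, so $\rho=\mathcal D+o(1)$ and (4) applies.
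\end{proof}

\section{Closing the argument}\label{sec:close}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(a) and (b)]
Glue the graph of $\Phi^e$ on $\{u\le3.5\}$ to the normal graph on $\{u\ge3.5\}$. They agree near the seam. In Case S, add the part of the local solution with $t\le T$ or $\tau\le\tau_0$. In Case L, restrict to $t\ge T_1$. Since $\tau^2=2tu$, Proposition \ref{prop:fresnel} bounds $\rho$ from below there if $T_1$ is large.

We obtain a smooth time-like minimal surface on which $\nu$ is bounded and $\rho$ is bounded below. Its projection to the half-space of $(t,x)$ is a local diffeomorphism. It is proper, because $\{t\le T',\ \uu\ge3\}$ is compact in $[\sigma_0,\infty)\times\Sigma$ for each $T'$. It has one sheet for large $|x|$. So the surface is the graph of a solution $\Phi$.

The lifts of $\partial_t$ and $\partial_{x^i}$ have Cartesian components that are smooth functions of $\nu$. In the frame $(\partial_\sigma,\nabla)$ their components, and the derivatives of these, are therefore $O(1/(\tau w))=O(1/\uu)$. Hence all Cartesian derivatives of $\nu$ are bounded, and the solution is globally smooth. In Case L, take $T_1$ as the initial time and rescale, so that the fronts lie in the unit half-strips.

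The rate in $C^\infty_{\rm loc}(\Omega)$ follows from $\partial^jf=O(\tau^{-1/2})$, since $\tau\approx t$ on compact subsets of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}(c)]
By Cauchy stability we may place the perturbation at time $T$ in Case S. In Case L we return to the original variables, where it is placed at time $T_1$. Add a constant $a>0$ to the potential, so that $u>9$ on the support of the perturbation.

We first check that $\Phi+a$ is still a normal graph for large $\sigma$, with $\|\chi_1\psi\|_m\lesssim\tau^{1/2}$. On the part that comes from $\Phi^e$, the proof of Lemma \ref{lem:collar} applies on $1\le\uu\le6+a$. On $\{u\ge3\}$, translation by $ae$ is the map
\[
(\sigma,\xi,w)\mapsto(\sigma+l,\ \xi,\ e^lw),\qquad l=\tfrac12\log(1+a/u).
\]
This map and its inverse have bounded derivatives on $\R\times\mathbb H^3$. By Lemma \ref{lem:sigma}(i), it moves $\R\times\Sigma$ to a normal graph of size $O(wl)=O(\tau^{-1})$, with all derivatives. So each derivative of the new height $f$ is bounded by $C\tau^{-1}$ plus derivatives of the old height at the corresponding point. Integrating over unit intervals of $\sigma$ and taking traces gives the claim.

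Fix a large $\sigma_0$. The perturbed solution agrees with the old one on $\{u\le8\}$. By Cauchy stability, their data at $\sigma_0$ are close in $C^\infty$. Proposition \ref{prop:boot} applies to both, with the same source $F^e$. The difference $\tilde\psi-\psi$ solves a homogeneous equation as in Lemma \ref{lem:damped}, with $\varpi\lesssim\tau^{-1/2}$. So
\[
\|(\tilde\psi-\psi)(\sigma)\|_m\lesssim_m e^{-\gamma(\sigma-\sigma_0)}\|(\tilde\psi-\psi)(\sigma_0)\|_m .
\]

In the frame adapted to $\Sigma$, the normal is a smooth function of $(f,\partial f)$. This frame has Cartesian size $O(1/w)$. Hence
\[
|\tilde\nu-\nu|\lesssim\uu^{-1}\sum_{j\le1}|\partial^j(\tilde\psi-\psi)| .
\]
The difference is supported in $\uu\ge4$, so the density stays bounded below. As before, $\tilde\Phi$ is a globally smooth solution.

The same bound holds for the surfaces obtained by interpolating linearly between $\psi$ and $\tilde\psi$. So for large $t$ these are graphs too. If $X'$ is the derivative of \eqref{eq:gauge} along the interpolation, then the potential at fixed $(t,x)$ changes at the rate $-\ip{X'}\nu/\rho=O(|\tilde\psi-\psi|)$. Since $\tau^2\gtrsim t$ on $\{\uu\ge4\}$, we obtain $|\tilde\Phi-\Phi|\lesssim t^{-\gamma/2}$. All derivatives of $\tilde\Phi-\Phi$ are bounded. Interpolation gives the stated decay for every $\delta<\gamma/2$.
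\end{proof}

\appendix
\section{Various computations}

\subsection{Verification of (\ref*{eq:cross}) and (\ref*{eq:crossnormal})}\label{app:cross}
For $\kappa>0$ write $\hat X=X_0+(\lambda_1k_2+\lambda_2k_1)/\kappa+yY$. Here $Y$ is a unit vector orthogonal to $\nu,k_1,k_2$, and $\ip{k_1}{k_2}=-\kappa$. Then
\[
\partial_{\lambda_1}X=\kappa^{-1}k_2+b_1\nu+\tfrac12b_1^2k_1,\qquad \partial_{\lambda_2}X=\kappa^{-1}k_1+b_2\nu+\tfrac12b_2^2k_2 .
\]
Both vectors are null, and their product is $-\kappa^{-1}(1-\frac12\kappa b_1b_2)^2$. Since $\partial_{\lambda_1}\partial_{\lambda_2}X=0$, the surface is minimal. The numerator of \eqref{eq:crossnormal} is orthogonal to both vectors and to $Y$, and its square is $(1-\frac12\kappa b_1b_2)^2$. The case $\kappa=0$ follows by continuity.

\subsection{The equation for \texorpdfstring{$\psi$}{psi}}\label{app:EL}
Let $g_f$ be the metric of the surface at distance $f$ from $\Sigma$. The volume element of \eqref{eq:gauge} is
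\[
e^{3\sigma}\bigl(\cosh^2f-\tfrac12|A|^2\sinh^2f\bigr)\sqrt{1-(\partial_\sigma f)^2+|\nabla f|^2_{g_f}}\ \D\sigma\,\D\mathrm{vol}_\Sigma .
\]
It has no linear part, and its quadratic part is $\frac12e^{3\sigma}\bigl(-(\partial_\sigma f)^2+|\nabla f|^2+(2-|A|^2)f^2\bigr)$. Solving the Euler--Lagrange equation for $\partial_\sigma^2f$ gives $(\partial_\sigma^2+3\partial_\sigma+2+H)f$ on the left, and terms at least quadratic in $f$ on the right. Multiplied by $\tau$, the left side is $L\psi$ and the right side has the form $B(f)\psi$.

\subsection{The diffraction profile}\label{app:fresnel}
In the variables $\uu$ and $\varsigma=\tan\theta$,
\[
L_*\mathcal D=\partial_\varsigma\bigl[2\uu\varsigma\,\partial_\uu\mathcal D-(1+\varsigma^2)\partial_\varsigma\mathcal D\bigr].
\]
The bracket is $-\partial_\theta\mathcal D$ at fixed $\UU$, which equals $-Q(\uu)/\pi$. For $\mathcal D_\infty$ it is constant. This gives (1).

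For $0<a<\UU$, the substitution $\sqrt\UU\sin\theta'$ shows that
\[
\frac1\pi\int_{\{\UU\cos^2\theta'>a\}}\Bigl(1-\frac a{\UU\cos^2\theta'}\Bigr)^{-1/2}\D\theta'=1 .
\]
Let $\alpha(a)\in[0,1]$ be the part of this integral with $\theta'<\theta$. By Fubini's theorem,
\[
\mathcal D=\varrho_\pm(0)+\int_0^\UU\bigl[\alpha(a)\varrho_+'(a)+(1-\alpha(a))\varrho_-'(a)\bigr]\,\D a .
\]
This gives (4). For $a\ge\uu$ we have $\alpha=1$ if $\theta>0$ and $\alpha=0$ if $\theta<0$, which gives (2).

Finally, $Q(a)-(\rho_+-\rho_-)$ is $O(1/(1+a))$, and so are its derivatives under $a\partial_a$. Also $\int(1+\UU\cos^2\theta')^{-1}\D\theta'\lesssim\UU^{-1/2}$, and $\uu^{-1}\cos\theta\le\UU^{-1/2}$ for $\uu\ge1$. The fields $\partial_\sigma$, $w\partial_w$ and $w\partial_y$ are combinations of $\UU\partial_\UU$ and $\cos\theta\,\partial_\theta$, with coefficients that are trigonometric polynomials in $\theta$. This gives (3).

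\section{List of symbols}
\begin{description}
\item[$\bg$, $\Omega$, $\Gamma$] Self-similar potential, subsonic region, sonic curve; \S\ref{sec:bg}.
\item[$\nu$, $k(\eta)$, $u$, $U_\eta$] State as a unit normal, null vectors, null functions; \eqref{eq:null}.
\item[$\Sigma$, $h$, $H$, $r$] Minimal surface, its density, the operator in \eqref{eq:jacobi}, distance to the junctions.
\item[$\mathfrak F$, $Z$] Generalized flows and relative energy vector; \S\ref{sec:tools}.
\item[$q$, $\dot q$, $V$, $\mathsf E$, $I$] Quantities in self-similar variables; \S\ref{sec:mono}.
\item[$\tau$, $\sigma$, $f$, $\psi$, $\uu$] Hyperboloidal time and the normal gauge; \eqref{eq:gauge}.
\item[$\Phi^e$, $\mathcal D$] Exterior solution and diffraction profile; \S\S\ref{sec:pert}--\ref{sec:density}.
\end{description}

\end{document}
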